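\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\pc}{\preccurlyeq}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\height}{ht}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
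\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\mo}{\mathfrak{o}}
\newcommand{\mpr}{\mathfrak{p}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\sm}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[Theta functions and the sup-norm problem]{Theta functions and the sup-norm problem for $\GL(2)$ over number fields}
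\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the sup-norm of a spherical Hecke--Maa{\ss} newform of square-free level on $\GL(2)$ over an arbitrary number field. The exponents are $1/4$ in the level, $9/44$ in the eigenvalues at the real places, and $3/16$ in the eigenvalues at the complex places. They hold simultaneously, they do not depend on the field, and each of them improves on the work of Blomer, Harcos, Maga and Mili\'cevi\'c. Unless the eigenvalues at the real places dominate the other parameters, we obtain $3/16$ at the real places as well.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The sup-norm problem}
How large can an $L^2$-normalized Laplace eigenfunction be at a single point? Local analysis gives an answer that is sharp on the sphere, but on an arithmetic quotient of hyperbolic space much more is expected. The basic example is a Hecke--Maa{\ss} newform $\phi$ of eigenvalue $\lambda$ on $\Gamma_0(N)\backslash\Hh^2$, where $N$ is square-free and the surface carries its probability measure. The local bound is then $\lambda^{1/4}N^{1/2}$. Iwaniec and Sarnak~\cite{IS} lowered the first exponent by amplification, and Blomer and Holowinsky~\cite{BHo} lowered the second. After further work of Harcos and Templier~\cite{HT}, Templier~\cite{Te} proved
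\[\|\phi\|_\infty\ll_\eps\lambda^{5/24+\eps}N^{1/3+\eps}.\]

The amplifier is held back by the possibility that most Hecke eigenvalues at small primes are close to zero. Iwaniec and Sarnak noted that a suitable lower bound for these eigenvalues would turn $5/24$ into $3/16$. This has been achieved for Eisenstein series~\cite{Yo} and dihedral forms~\cite{Hu}. In the level aspect, Khayutin, Nelson and Steiner~\cite{KNS} avoided amplification by writing a fourth moment as the norm of a theta function, and they obtained $\|\phi\|_\infty\ll_{\lambda,\eps}N^{1/4+\eps}$. Steiner~\cite{St} made this explicit in the form $\lambda^{3/8+\eps}N^{1/4+\eps}$, which exceeds the local bound in the eigenvalue.

\subsection{General number fields}
Let $F$ be a number field, and let $\phi$ be a newform on $\GL_2$ over $F$ of square-free level $\mn$, with Laplace eigenvalues $\lambda_v$ at the archimedean places. Put
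\[|\lambda|_\RR:=\prod_{\text{$v$ real}}\lambda_v,\qquad|\lambda|_\CC:=\prod_{\text{$v$ complex}}\lambda_v^2,\qquad|\lambda|_\infty:=|\lambda|_\RR|\lambda|_\CC.\]
Following the case of $\QQ(i)$ in \cite{BHM}, Blomer, Harcos, Maga and Mili\'cevi\'c~\cite{BHMM} proved
\begin{equation}\label{old1}
\|\phi\|_\infty\ll_{F,\eps}|\lambda|_\infty^{5/24+\eps}(\N\mn)^{1/3+\eps}+|\lambda|_\RR^{1/8+\eps}|\lambda|_\CC^{1/4+\eps}(\N\mn)^{1/4+\eps}.
\end{equation}
This saves nothing in $|\lambda|_\CC$. When $F$ differs from its maximal totally real subfield $F_0$, they also showed
\begin{equation}\label{old2}
\|\phi\|_\infty\ll_{F,\eps}\bigl(|\lambda|_\infty^{1/2}\N\mn\bigr)^{\frac12-\frac1{8[F:F_0]-4}+\eps},
\end{equation}
and they asked for a saving that does not deteriorate with the field. Assing~\cite{As} extended both bounds to general level and central character, with the same exponents in the square-free case. The difficulty is that one has to count matrices near a maximal compact subgroup of $\GL_2(F_\infty)$, and in general this subgroup is not defined over $F$.

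Our argument has no amplifier. As in \cite{KS,KNS}, we write $\phi(h)^2$ as the inner product of a theta function on $\SL_2$ with a form $\phi'$ in the representation generated by $\phi$. Splitting a matrix into its scalar and traceless parts factors the theta function as a product $\theta_1\theta_3$ of a unary and a ternary one. This factorization is central to Nelson's work on the distribution of $|\phi|^2$, see \cite{Ne1,Ne2}. The fourth moment method amounts to the estimate $\|\phi'\|_2\|\theta_1\theta_3\|_2$, whereas we use
\[\|\phi'\theta_1\|_2\,\|\theta_3\|_2.\]
The first factor is a Rankin--Selberg integral. By a Siegel--Weil formula, the square of the second is a regularized sum over $2\times2$ matrices with no condition on the determinant.

At the complex places, both factors lead to counting lattice points near a rotating real subspace. We solve this problem in every number field by playing positivity against Poisson summation. Thickening the region can only increase the count, while it shortens the dual sum, which is of the same shape; the step can therefore be repeated (Section~\ref{counting}). The pattern is borrowed from Heath-Brown's proof of the quadratic large sieve~\cite{HB}. It takes the place of the rigidity arguments in \cite{BHMM}.

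At the real places, the estimate above would only return the local bound. We therefore apply it to the coefficients of $\phi$ against wave packets placed on a small circle around $h$. If $\phi(h)$ is large, then these coefficients are large on average, while the corresponding functions $\theta_3$ are nearly orthogonal. Related decompositions have been combined with amplification in \cite{Mar,HH}. Finally, the matrix sum has cancellation in the trace, and this carries us below $5/24$.

\subsection{Main results}
We normalize $\phi$ with respect to the invariant probability measure.

\begin{theorem}\label{thm1}
Let $F$ be any number field. Let $\phi$ be a cuspidal Hecke--Maa{\ss} newform on $\GL_2$ over $F$ with square-free level $\mn$ and trivial central character, spherical at infinity, and with $\|\phi\|_2=1$. Then, for every $\eps>0$,
\[\|\phi\|_\infty\ll_{F,\eps}|\lambda|_\RR^{9/44+\eps}\,|\lambda|_\CC^{3/16+\eps}\,(\N\mn)^{1/4+\eps}.\]
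\end{theorem}

Since $3/16<9/44<5/24$, this is stronger than \eqref{old1} and \eqref{old2} in each parameter and for each field, and it answers the question raised in \cite{BHMM}. Over $\QQ$ it reads $\lambda^{9/44+\eps}N^{1/4+\eps}$, which improves the hybrid bounds of \cite{Te} and \cite{St}. Our second result is stronger when the level or the complex places account for enough of the conductor.

\begin{theorem}\label{thm2}
For $F$ and $\phi$ as in Theorem~\ref{thm1}, we have
\[\|\phi\|_\infty\ll_{F,\eps}|\lambda|_\infty^{3/16+\eps}(\N\mn)^{1/4+\eps}+|\lambda|_\RR^{5/24+\eps}|\lambda|_\CC^{1/6+\eps}(\N\mn)^{5/24+\eps}.\]
In particular, if $|\lambda|_\RR\ll|\lambda|_\CC(\N\mn)^2$, then
\begin{equation}\label{goal}
\|\phi\|_\infty\ll_{F,\eps}|\lambda|_\infty^{3/16+\eps}(\N\mn)^{1/4+\eps}.
\end{equation}
\end{theorem}

The bound \eqref{goal} is what one would hope to obtain from an ideal amplifier. Theorem~\ref{thm2} proves it for every $\phi$ when $F$ is totally complex, and for $\lambda\ll N^2$ when $F=\QQ$. We have not been able to prove it in the remaining range; see Remark~\ref{final}.

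\begin{convention}
The field $F$ is fixed throughout, and implied constants may depend on it.
\end{convention}

\section{Basic setup and notation}\label{setup}

Let $n$, $\mo$, $\md$, $\Aa$ be the degree, the ring of integers, the different and the adele ring of $F$, and let $\psi$ be the standard character of $\Aa/F$. Additive measures are self-dual, and $[\SL_2]:=\SL_2(F)\backslash\SL_2(\Aa)$ has volume $1$. The module of an idele $\alpha$ is $|\alpha|=\prod_v|\alpha_v|_v$. On $\RR$ and $\CC$, the symbol $|\cdot|$ without a subscript is the usual absolute value. For a tuple $r=(r_v)_{v\mid\infty}$ of positive numbers we put
\[r_\RR:=\prod_{\text{$v$ real}}r_v,\qquad r_\CC:=\prod_{\text{$v$ complex}}r_v,\qquad|r|_\infty:=r_\RR r_\CC^2.\]

Let $\pi$ be the representation generated by $\phi$. By multiplicity one, we may take $\phi$ real-valued. Write $\lambda_v=1/4+t_v^2$ for real $v$ and $\lambda_v=1+4t_v^2$ for complex $v$, and put
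\[T_v:=\max(1,|t_v|),\qquad N:=\N\mn,\qquad Q:=N|T|_\infty.\]
Thus $|\lambda|_\RR\asymp T_\RR^2$ and $|\lambda|_\CC\asymp T_\CC^4$. We fix a small $\eta>0$ and set $Z:=Q^\eta$. The relation $A\pc B$ means that $A\ll_\eta Z^CB$, where $C$ depends only on $F$, and $A\approx B$ means that $A\pc B\pc A$. A quantity is \emph{negligible} if it is $O_{\eta,A}(Q^{-A})$ for all $A$. For a function on a Euclidean space, this includes rapid decay at infinity. A smooth function on $\RR^k$ is \emph{adapted} to $(\ell_1,\dots,\ell_k)$ if, for an absolute constant $C$, it is supported in $|x_i|\leq Z^C\ell_i$, and its derivatives of each order $j\geq0$ in the variables $x_i/\ell_i$ are $\ll_jZ^{C(1+j)}$.

We fix a prime $\mpr_0\nmid2\md$. Let $S_0$ be the set of primes dividing $2\md\mpr_0$, and let $S$ consist of $S_0$, the primes dividing $\mn$, and the archimedean places. A product of bounded factors over $S$ is $\pc1$.

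Let $B$ be the algebra of $2\times2$ matrices and $V\subset B$ the traceless subspace. We write $\gamma=t+\beta$ with $t$ scalar and $\beta\in V$, and we put $\bar\gamma:=t-\beta$. Fourier transforms on $B$ refer to the pairing $\psi(\tr\gamma\bar\gamma')$. For $v\mid\infty$ we put $|\gamma|^2:=\frac12\sum|\gamma_{ij}|^2$ and decompose $\gamma=\gamma^++\gamma^-$ orthogonally, where
\[\gamma^\pm\in B_v^\pm:=\left\{\begin{pmatrix}p&q\\\mp\ov q&\pm\ov p\end{pmatrix}:p,q\in F_v\right\}.\]
Then $\re\det\gamma=|\gamma^+|^2-|\gamma^-|^2$. Right multiplication by $\bj:=\diag(1,-1)\in\GL_2(F_\infty)$ interchanges $B_v^+$ and $B_v^-$. At the finite places, $\hat\cO=\prod\cO_\mpr$ is the order of integral matrices with lower left entry divisible by $\mn$. For $\mpr\mid\mn$ we have the Atkin--Lehner element $w_\mpr:=\sm01{\varpi_\mpr}0$, and $w_\mm:=\prod_{\mpr\mid\mm}w_\mpr$ for $\mm\mid\mn$. The dual of $\hat\cO$ is $\md^{-1}\hat\cO w_\mn^{-1}$.

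We need three facts from \cite{BHMM}. Let $\|(c,d)\|_v$ be $(|c|^2+|d|^2)^{[F_v:\RR]/2}$ for $v\mid\infty$, let it be $\max((\N\mpr)^{1/2}|c|_v,|d|_v)$ for $v=\mpr\mid\mn$, and let it be $\max(|c|_v,|d|_v)$ otherwise. Put $\|\cdot\|:=\prod_v\|\cdot\|_v$ and $\height(g):=|\det g|\,\|(0,1)g\|^{-2}$. This height is right invariant under $\bj$ and the $w_\mpr$. First, by \cite[Sections~4--5]{BHMM}, it suffices to bound $\phi(h)$ for matrices $h=\sm yx01\in\GL_2(\Aa)$ satisfying
\begin{equation}\label{special}
|y|\gg N^{-1},\qquad\height(\delta h)\ll|y|\quad\text{for all }\delta\in\GL_2(F).
\end{equation}
We fix such an $h$ and put $Y:=|y|\sqrt N$. Second, the Fourier bound \cite[Lemma~9]{BHMM} gives
\begin{equation}\label{fourier}
|\phi(h)|^4\pc|T|_\infty^{2/3}+N|T|_\infty^2Y^{-2}.
\end{equation}
We may therefore assume that $Q$ is large in terms of $\eta$, and that $Y\leq Q$. Third, by \cite[Lemma~7]{BHMM}, an adelic box $\{\xi:|\xi_v|_v\leq|\alpha_v|_v\text{ for all }v\}$ contains $O(|\alpha|)$ nonzero elements of $F$. Hence any translate of it contains $O(1+|\alpha|)$ elements of $F$. We call $|\alpha|$ the size of the box.

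We also use the following results on $L$-functions. The local components of $\pi$ satisfy the Ramanujan conjecture up to the exponent $7/64$ \cite{BB}. The adjoint lift $\Ad\pi$ is automorphic \cite{GJ}, and
\begin{equation}\label{adjoint}
L(1,\Ad\pi)\approx1,\qquad\sum_{\N\ma\leq X}|\lambda_{\Ad\pi}(\ma)|^2\ll_\eps X(QX)^\eps.
\end{equation}
For the first estimate see \cite{HL} and \cite[Prop.~3.2]{Ma}, and for the second see \cite{Li}.

\section{Theta functions}\label{theta}

Our adelic Schwartz functions are factorizable, and outside $S$ they are the characteristic functions of the integral points. Let $\omega$ denote the Weil representation attached to $\psi$ and a quadratic space. For a Schwartz function $\Phi$ on the space $(B(\Aa),\det)$ we put
\[\Theta(g,h'):=\sum_{\gamma\in B(F)}\omega(g)\Phi(h'^{-1}\gamma h'),\qquad g\in\SL_2(\Aa),\quad h'\in\GL_2(\Aa).\]
We have $\det(t+\beta)=t^2+\det\beta$. Thus, if $\Phi(t+\beta)=\Phi_1(t)\Phi_3(\beta)$, then $\Theta(g,h')=\theta_1(g)\theta_3(g,h')$, where
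\[\theta_1(g):=\sum_{t\in F}\omega(g)\Phi_1(t),\qquad\theta_3(g,h'):=\sum_{\beta\in V(F)}\omega(g)\Phi_3(h'^{-1}\beta h')\]
are genuine functions on the metaplectic cover.

Let $\phi'\in\pi$ be a smooth vector with Whittaker function $\prod W_v$, where $W_v$ is spherical with $W_v(1)=1$ for $v\notin S$. We write $W_v(\alpha)$ for $W_v(\diag(\alpha,1))$, and $\|W_v\|$ for its norm in $L^2(F_v^\times)$. This norm is $\GL_2(F_v)$-invariant. For $v\in S$, the Kirillov model allows us to prescribe $W_v\in C_c^\infty(F_v^\times)$ freely. We study
\[I(h'):=\int_{[\SL_2]}\Theta(g,h')\ov{\phi'(g)}\,dg.\]

\begin{lemma}\label{shimizu}
Let $U:=\bigotimes_{v\in S}U_v$, where
\[U_v:=\int_{B(F_v)}\Phi_v(\gamma)\ov{W_v(\det\gamma)}\,\pi_v(\gamma)\,\frac{d\gamma}{|\det\gamma|_v}.\]
Then $I(h')=c\sum_\varphi(U\varphi)(h')\ov{\varphi(h')}$ with a constant $c\approx1$. Here $\varphi$ runs through an orthonormal basis of the vectors of $\pi$ that are spherical outside $S$.
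\end{lemma}

\begin{proof}
This is the Shimizu correspondence \cite{Sh} in the explicit form of Waldspurger~\cite[Prop.~5]{Wa}, and we only recall the normalization. The function $I$ is the diagonal restriction of the theta lift of $\ov{\phi'}$, which lies in $\pi\otimes\ov\pi$. Its inner product with $\varphi_1\otimes\ov{\varphi_2}$ is a fixed multiple of $\langle\varphi_3,\phi'\rangle$, where $\varphi_3\in\pi$ is the lift of $\ov{\varphi_1}\otimes\varphi_2$ in the opposite direction. By unfolding, the Whittaker function of $\varphi_3$ at $\diag(\alpha,1)$ is a fixed multiple of
\[|\alpha|\int_{\det\gamma=\alpha}\Phi(\gamma)\langle\pi(\gamma)\varphi_2,\varphi_1\rangle\,d\gamma,\]
with the measure transported from $\SL_2(\Aa)$. By the Rankin--Selberg formula, $\langle\varphi_3,\phi'\rangle$ is $L(1,\Ad\pi)$ times the pairing of the two Whittaker functions over $\prod_{v\in S}F_v^\times$, up to factors $\asymp1$ at $v\in S$. This pairing is $\langle U\varphi_2,\varphi_1\rangle$ up to such factors, and we conclude by \eqref{adjoint}.
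\end{proof}

For a Schwartz function $\Psi$ on $B(\Aa)$, let $\cE(\Psi)$ be the value at $s=2$ of the continuation of
\[\int_{\Aa^\times/F^\times}\sum_{0\neq\gamma\in B(F)}\Psi(\alpha\gamma)|\alpha|^s\,d^\times\alpha,\qquad\re s>4.\]
Poisson summation gives, for any $L_0>0$,
\begin{equation}\label{tate}
\begin{split}
\cE(\Psi)=\int_{|\alpha|\geq1/L_0}\sum_{\gamma\neq0}\Psi(\alpha\gamma)|\alpha|^2\,d^\times\alpha&+\int_{|\alpha|\geq L_0}\sum_{\gamma\neq0}\hat\Psi(\alpha\gamma)|\alpha|^2\,d^\times\alpha\\
&+O\bigl(|\Psi(0)|L_0^{-2}+|\hat\Psi(0)|L_0^2\bigr).
\end{split}
\end{equation}
We say that $\Psi_v$ \emph{matches} $\Phi_{3,v}$ if, for all $\gamma\in\GL_2(F_v)$,
\begin{equation}\label{match}
\int_{F_v^\times}\Psi_v(\alpha\gamma)|\alpha|_v^2\,d^\times\alpha=f_v(\gamma):=|\det\gamma|_v^{-1}\int_{V(F_v)}\Phi_{3,v}(\gamma\beta\gamma^{-1})\ov{\Phi_{3,v}(\beta)}\,d\beta.
\end{equation}
The next lemma is a boundary case of the Siegel--Weil formula, for which see \cite{GQT}. We give a direct proof of the version we need.

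\begin{lemma}\label{siegelweil}
Suppose that $\Psi_v$ matches $\Phi_{3,v}$ for all $v\in S$. Suppose also that some subgroup of $\SL_2(F_{\mpr_0})$ acts on $\Phi_3$ by conjugation, and on $\Psi$ by left translation, through the same nontrivial character. Then there is a constant $c\asymp1$ such that, whenever $\det h_1=\det h_2$,
\[\int_{[\SL_2]}\theta_3(g,h_1)\ov{\theta_3(g,h_2)}\,dg=c\,\cE\bigl(\gamma\mapsto\Psi(h_1^{-1}\gamma h_2)\bigr).\]
\end{lemma}

\begin{proof}
Identify $\bigwedge^2B$ with $V\oplus V$ by sending $\gamma\wedge\gamma'$ to the traceless parts $(\beta_1,\beta_2)$ of $(\gamma'\bar\gamma,\bar\gamma\gamma')$. These are $t\beta'-t'\beta\pm\frac12[\beta,\beta']$. In a suitable basis $e_1,e_2,e_3$ of $V(F)$, and in the coordinates $(x,y)=(t\beta'-t'\beta,\beta\times\beta')$ on $\bigwedge^2B$, the form $\det\beta_1-\det\beta_2$ becomes $x\cdot y$. It is preserved by $\SL(B)\cong\SL_4$. Put $\varphi:=\Phi_3\otimes\ov{\Phi_3}$, so that $\theta_3\ov{\theta_3}$ is the theta function $\theta(g;\varphi)$ of this space. We have $\beta_1=\gamma\beta_2\gamma^{-1}$, so the substitution $\gamma'\mapsto\bar\gamma^{-1}\gamma'$ shows that
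\begin{equation}\label{wedge}
f_v(\gamma)=\int_{B(F_v)/F_v\gamma}\varphi_v(\gamma\wedge\gamma')\,d\gamma'.
\end{equation}
Here we suppress fixed constants, which are $1$ at almost all places. In particular, $f_v$ extends smoothly to all $\gamma\neq0$, and for $v\notin S$ the left side of \eqref{match} is $\zeta_v(2)f_v$.

For $\mathbf u\in\SL(B)(\Aa)$ put
\[D(\mathbf u):=\int_{[\SL_2]}\theta(g;\varphi\circ\mathbf u)\,dg-\zeta_F^S(2)^{-1}\cE(\Psi\circ\mathbf u).\]
As $\omega(g)$ commutes with conjugation, our hypothesis gives $\omega(g)\varphi(0)=0$ for all $g$. Hence the integrand decays rapidly. The function $D$ is right invariant under $\SL(B)(F)$.

For $u\in\Aa^3$, let $\mathbf n(u)$ be the map $t+\beta\mapsto(t+u\cdot\beta)+\beta$. We claim that $D(\mathbf u\mathbf n(u))$ is independent of $u$. Since $\SL_3(F)$ acts transitively on the nonzero frequencies, it suffices to show that the Fourier coefficient at $e_3$ vanishes. We absorb $\mathbf u$ into $\varphi$ and $\Psi$.

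By Poisson summation in $t$, the coefficient of $\cE$ is
\[\int_{\Aa^\times}\Bigl(\int_\Aa\Psi(\alpha(t+e_3))\psi(-t)\,dt\Bigr)|\alpha|^2\,d^\times\alpha=\zeta_F^S(2)\prod_v\int_{F_v}f_v(t+e_3)\psi(-t)\,dt.\]
The outer integral converges with any power of $|\alpha|$, so the continuation in $s$ causes no difficulty.

On the other side, let $\tilde\varphi(\xi,y):=\int\varphi(x,y)\psi(-x\cdot\xi)\,dx$. In this model $\SL_2$ acts linearly on the pair $(\xi,y)$, and $\mathbf n(u)$ acts by the factor $\psi(u\cdot(\xi\times y))$. The rational pairs with $\xi\times y=e_3$ form one free $\SL_2(F)$-orbit. The coefficient of the theta integral is therefore the product of the integrals of $\tilde\varphi_v$ over $\{\xi_3=y_3=0,\ \xi_1y_2-\xi_2y_1=1\}$. Detecting the last equation by Fourier inversion and integrating over $\xi_1,\xi_2$, we find that the local integral equals
\[\int_{F_v}\psi(-t)\int\varphi_v(ty_2,-ty_1,x_3;y_1,y_2,0)\,dx_3\,dy_1\,dy_2\,dt.\]
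By \eqref{wedge}, the inner integral is $f_v(t+e_3)$, which is $O(|t|_v^{-2})$. This proves the claim.

The elements $\mathbf n(u)$ and $\SL(B)(F)$ generate a dense subgroup, so $D$ is constant. By hypothesis, $D$ also transforms by a nontrivial character of a subgroup. Hence $D=0$, and we take $\mathbf u\gamma=h_1^{-1}\gamma h_2$.
\end{proof}

\section{Counting points near real subspaces}\label{counting}

We treat two counting problems together. In both, $r=(r_v)_{v\mid\infty}$ satisfies $0<r_v\leq1$.
\begin{itemize}
\item[(A)] Here $E=F^2$, $d=2$, $\hat\Lambda=\hat\mo^2$ and $\iota(x)=x$. At complex places $x^-:=i\im x$. At real places $x^-:=0$ and $r_v=1$. The symbols $N$, $m$, $Y$ are to be read as $1$, and $\kappa$ is to be ignored.
\item[(B)] Here $E=B(F)$, $d=4$, $\hat\Lambda=\hat\cO$ and $\iota(x)=h^{-1}xh\kappa$, where $\kappa=w_\mm\bj^e$ with $\mm\mid\mn$ and $e\in\{0,1\}$. We put $m:=\N\mm$ and $\kappa^*:=w_{\mn/\mm}\bj^{1-e}$.
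\end{itemize}
Consider the box and the shell
\begin{align*}
\cB(r)&:=\hat\Lambda\times\prod_{v\mid\infty}\{x:|x|\leq1,\ |x^-|\leq r_v\},\\
\cA(r)&:=\hat\Lambda\times\prod_{v\mid\infty}\{x:\tfrac12<|x|\leq1,\ |(\zeta x)^-|\leq r_v\text{ for some $\zeta\in F_v$ with $|\zeta|=1$}\}.
\end{align*}
For $L>0$, let $\langle\Omega\rangle_L$ be $L^{-d/2}$ times the average of $\#\{0\neq x\in E:\alpha\iota(x)\in\Omega\}$ over the idele classes $\alpha$ of module $\sqrt m/L$. We put
\[\cS_\kappa(L,r):=r_\CC^{-1}\langle\cB(r)\rangle_L,\qquad\cC_\kappa(L,r):=\langle\cA(r)\rangle_L,\qquad\cV(L,r):=\frac{(L|r|_\infty)^{d/2}}{Nr_\CC}.\]
The count $\cS$ is suited to Poisson summation, while $\cC$ is monotone in $r$.

\begin{lemma}\label{reflection}
With $D=(D_v)_{v\mid\infty}$ running through tuples from $\{1,2,4,\dots\}$, we have
\begin{equation}\label{StoC}
\cS_\kappa(L,r)\ll\sum_DD_\CC|D|_\infty^{-d/2}\,\cC_\kappa\bigl(L/|D|_\infty,\min(1,Dr)\bigr).
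\end{equation}
If $r_v\leq r'_v\leq1$ for all $v$, and $c>0$ is fixed, then
\begin{equation}\label{CtoS}
\cC_\kappa(L,r)\ll_c\cV(L,r')+\cS_{\kappa^*}(L^*,r'),\qquad L^*:=\frac{c\sqrt N}{L|r'|_\infty}.
\end{equation}
\end{lemma}

\begin{proof}
The average over $\alpha$ includes an average over rotations $\zeta$ at each complex place. If $1/2<D_v|x|\leq1$, then the set of $\zeta$ with $|(\zeta x)^-|\leq r_v$ has measure $\ll D_vr_v$. If this set is nonempty, then $D_vx$ lies in the shell with parameter $\min(1,D_vr_v)$. This gives \eqref{StoC}.

In the other direction, a point of $\cA(r)\subset\cA(r')$ is moved into $\cB(2r')$ by a set of rotations of measure $\gg r'_\CC$. For a lattice $\Lambda$ and a symmetric convex body $\Omega$ with polar body $\Omega^\circ$, Poisson summation with a band-limited majorant gives
\[\#(\Lambda\cap\Omega)\ll_{c'}\frac{\vol\Omega}{\covol\Lambda}\,\#(\Lambda^*\cap c'\Omega^\circ)\]
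for any $c'>0$. In our case the ratio is $\asymp L^d|r'|_\infty^{d/2}/N$. The zero vector of $\Lambda^*$ thus contributes $\cV(L,r')$.

At $v$, the polar body is comparable to $r_v'^{-1}\{|x|\leq1,\ |x^+|\leq r_v'\}$. In case (B), the dual count is therefore of the original type, with $\kappa w_\mn\bj$ in place of $\kappa$, and with $r'/(\alpha\det\kappa)$ times a fixed idele in place of $\alpha$. Now $\kappa w_\mn\bj$ is a scalar multiple of $\kappa^*$, and $L$ is determined by $|\alpha|^2|\det\kappa|=L^{-2}$. Hence the new parameter is $L^*$. Case (A) is the same, with multiplication by $i$ at the complex places in place of $\bj$. Since $(LL^*|r'|_\infty)^{d/2}\asymp N$, we obtain \eqref{CtoS}.
\end{proof}

The recursion ends in one of the ranges of the next lemma. With a small constant $c_0>0$, put $L_\kappa:=c_0$ if $Y\leq1$, and $L_\kappa:=c_0N|y|/\sqrt m$ if $Y>1$.

\begin{lemma}\label{ends}
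\emph{(a)} Both $\cS_\kappa(L,r)$ and $\cC_\kappa(L,r)$ vanish for $L<c_0\min(1,1/Y)$.

\emph{(b)} If $L\geq L_\kappa$, then $\cC_\kappa(L,r)\ll1+L^{d/2}/N$.

\emph{(c)} If $Y>1$ and $L<L_\kappa$, then $\cC_\kappa(L,r)\ll1+Y^2r_\RR^2r_\CC+\cV(L,r)$. If in addition $P:=L|r|_\infty|y|\sqrt m\leq c_0$, then $\cC_\kappa(L,r)\ll1$.
\end{lemma}

\begin{proof}
Case (A) follows by counting the two coordinates separately. We turn to case (B), and let $\gamma\neq0$ satisfy $\alpha\iota(\gamma)\in\cB(1)$.

(a) If $\det\gamma\neq0$, then $L^{-2}=|\det(\alpha\iota(\gamma))|\ll1$. Otherwise $\gamma=Ju^{\mathsf T}u'$, where $J=\sm01{-1}0$ and $u,u'\in F^2$ are nonzero rows. Then $\iota(\gamma)=(\det h)^{-1}J(uh)^{\mathsf T}(u'h\kappa)$. Inspecting the four entries, we see that $Ju_1^{\mathsf T}u_2\in\cO_\mpr$ implies $\|u_1\|_\mpr\|u_2\|_\mpr\leq(\N\mpr)^{1/2}$ for $\mpr\mid\mn$. Hence
\[|\alpha|\,|\det h|^{-1}\|uh\|\,\|u'h\kappa\|\ll\sqrt N.\]
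By \eqref{special}, the left side is $\gg1/(L|y|)$. Thus $L\gg1/Y$.

(b) First let $Y\leq1$. We are counting the points in a ball of radius $O(1)$ of an $\mo$-lattice $\Lambda\subset B(F_\infty)$ of covolume $\asymp N/L^4$. By the proof of (a) and scaling, its nonzero vectors have length $\gg L^{-1/n}$. Those of $\Lambda^*$ likewise have length $\gg(\sqrt N/L)^{-1/n}$. Suppose that the points span an $F$-subspace $E'$ of dimension $j$. Then $\Lambda\cap E'$ has $jn$ independent vectors of bounded length, so the number of points is $\ll1/\covol(\Lambda\cap E')$. We have
\[\covol(\Lambda\cap E')=\covol(\Lambda)\covol(\Lambda^*\cap E'^\perp).\]
Minkowski's theorem, applied to each side, bounds the number of points by $O(L^j\min(1,N^{1-j/2}))$. This is $\ll L^2+L^4/N$.

Now let $Y>1$, and put $\ell:=L/\sqrt m$. The matrix
\[\alpha h^{-1}\gamma h=\alpha\begin{pmatrix}\gamma_{11}-x\gamma_{21}&(\gamma_{12}+x\gamma_{11}-x\gamma_{22}-x^2\gamma_{21})/y\\y\gamma_{21}&\gamma_{22}+x\gamma_{21}\end{pmatrix}\]
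is bounded at infinity, and at the finite places it lies in $\sm{\mo}{\mm^{-1}}{\mn\mm^{-1}}{\mo}$. So $\gamma_{21}$ lies in a box of size $\asymp L\sqrt m/(N|y|)$. Given $\gamma_{21}$, each diagonal entry lies in a translated box of size $\asymp\ell$, and then $\gamma_{12}$ lies in one of size $\asymp L|y|\sqrt m$. For $L\geq L_\kappa$ the first and last sizes are $\gg1$. The count is then $\ll(L^2m/N)(1+\ell^2)\ll L^2+L^4/N$.

(c) In this range $\gamma_{21}=0$. An upper triangular matrix in $\cA(r)$ has upper right entry $O(r_v)$ at each $v\mid\infty$. At the real places, its diagonal entries differ by $O(r_v)$. A nonzero diagonal therefore requires $\ell\gg1$, and it accounts for $O(\ell(1+\ell r_\RR)(1+P))$ matrices. A zero diagonal requires $P>c_0$, and it accounts for $O(P)$ matrices. This proves the second claim. In general we obtain $O(\ell^2+P^2+\ell^2r_\RR P)$ matrices. Finally, $P^2\leq L^2Y^2r_\RR^2r_\CC$, and
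\[L^{-2}\ell^2r_\RR P\leq L|y|r_\RR^2r_\CC^2=\bigl(Y^2r_\RR^2r_\CC\cdot\cV(L,r)\bigr)^{1/2}.\qedhere\]
\end{proof}

\begin{lemma}\label{count}
Suppose that $L$ and all $1/r_v$ are at most a fixed power of $Q$. Then
\begin{align}
\cS(L,r)&\pc1+Lr_\CC&&\text{in case \emph{(A)}},\label{countA}\\
\cS_\kappa(L,r)&\pc1+Y^2r_\RR^2r_\CC+L^2r_\RR^2r_\CC^3/N&&\text{in case \emph{(B)}}.\label{countB}
\end{align}
\end{lemma}

\begin{proof}
We prove by induction on $k\geq0$ that, for all $\kappa$ and $r$,
\begin{equation}\label{induction}
\cC_\kappa(L,r)\ll_kZ^2+\cV(L,r),\qquad L_\kappa\leq L\leq Z^k.
\end{equation}
For $L^2\leq Z\sqrt N$, and in particular for $k=0$, this follows from Lemma~\ref{ends}(b). Otherwise choose $r\leq r'\leq1$ with
\[|r'|_\infty=\max\bigl(|r|_\infty,Z\sqrt N/L^2\bigr).\]
Then $r'_\CC\geq|r'|_\infty^{1/2}\geq1/L$. If $r'\neq r$, it follows that $\cV(L,r')\leq(Z\sqrt N/L)^{d/2}L/N\leq Z^2$. We apply \eqref{CtoS} with $c=c_0^2$, and then \eqref{StoC}, in which the coefficients have a bounded sum. It remains to bound $\cC_{\kappa^*}(L'',r'')$ for parameters satisfying
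\[L''\leq L/Z,\qquad L''|r''|_\infty\leq c_0^2\sqrt N/L,\qquad r''_\CC\geq1/L.\]
These inequalities give $\cV(L'',r'')\leq1$. So if $L''\geq L_{\kappa^*}$, the induction hypothesis gives $O_k(Z^2)$. If $L''<L_{\kappa^*}$ and $Y\leq1$, the count vanishes. If $L''<L_{\kappa^*}$ and $Y>1$, then
\[L''|r''|_\infty|y|\sqrt{N/m}\leq c_0L_\kappa/L\leq c_0,\]
and Lemma~\ref{ends}(c) gives $O(1)$. This proves \eqref{induction}.

Together with Lemma~\ref{ends}, we get $\cC_\kappa(L,r)\pc1+\cV(L,r)$, with the additional term $Y^2r_\RR^2r_\CC$ in case (B). We insert this into \eqref{StoC}. The sum over $D$ costs at most a factor $O(\log(2/r_v))$ at each real place.
\end{proof}

\section{The unary theta function}\label{unary}

\begin{lemma}\label{unarylemma}
Let $1\leq R_v\leq T_v$ for real $v$, and put $R:=\prod R_v$. Suppose that $\Phi_{1,v}$ is adapted to $1/R_v$ at the real places, and that it equals $\exp(-\pi(\re t)^2-\pi(ZT_v\im t)^2)$ at the complex places. Suppose that it belongs to a fixed finite set for $v\in S_0$, and that it is $1_{\mo_v}$ at the other finite places. Let $W_v=1_{\mo_v^\times}$ for finite $v\in S$. Then
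\[\int_{[\SL_2]}|\phi'\theta_1|^2\pc\frac1{RT_\CC}\prod_{v\mid\infty}\|W_v\|^2.\]
\end{lemma}

\begin{proof}
As in \cite{Ne1}, Poisson summation gives $|\theta_1(g)|^2=\sum_{x\in F^2}\cW(xg)$, where
\[\cW_v(x_1,x_2):=\int_{F_v}\Phi_{1,v}\Bigl(\frac{u+x_1}2\Bigr)\ov{\Phi_{1,v}\Bigl(\frac{u-x_1}2\Bigr)}\psi(ux_2)\,du.\]
At a real place, $R_v\cW_v$ is a bump function on a box $R_v^{-1}\times R_v$. At a complex place, $ZT_v\cW_v$ is a Gaussian on a box $1\times(ZT_v)^{-1}\times1\times ZT_v$. Hence $\|\cW_v\|_1+\|\hat\cW_v\|_1$ is $\pc1/R_v$ and $\pc1/T_v$, respectively. Each derivative along the dilations costs a factor $\pc1$ in these bounds, and each derivative along the rotations $x\mapsto e^{i\vartheta}x$ costs a factor $\pc T_v$.

The term $x=0$ contributes $\cW(0)\int_{[\SL_2]}|\phi'|^2$. The integral is a sum of inner products of $\phi'$ with its quadratic twists, of which at most four are nonzero. By \eqref{adjoint} it is $\pc\prod_{v\mid\infty}\|W_v\|^2$, which is acceptable.

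To the other terms we apply Mellin inversion in the determinant and Rankin--Selberg unfolding. They contribute a fixed multiple of
\begin{equation}\label{mellin}
\int L^S(s,\pi\times\pi\otimes\chi)\prod_{v\in S}\cJ_v(s,\chi)\,d\chi
\end{equation}
at $s=2$. Here $\chi$ runs through the unitary dual of $\Aa^\times/F^\times$, and
\[\cJ_v(s,\chi):=\int_{\sm1*01\backslash\GL_2(F_v)}|W_v(g)|^2\,\cW_v((0,1)g)\,\chi_v(\det g)|\det g|_v^s\,dg.\]
By the invariance of $W_v$ and $\cW_v$ under $\diag(u,1)$ for suitable units $u$, only characters with bounded conductor supported on $S_0$ occur. The invariance of $\|W_v\|$ gives
\begin{equation}\label{lineone}
\cJ_v(s,\chi)\ll\|\cW_v\|_1\|W_v\|^2,\qquad\re s=1.
\end{equation}
We move $s$ to $1/2$. The poles come from the self-twists of $\pi$, and their residues are acceptable by \eqref{adjoint} and \eqref{lineone}.

Let $C_v(\chi)$ be the analytic conductor of $\pi_v\times\pi_v\otimes\chi_v$. In the manner of \cite{MV}, we claim the local convexity bound
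\begin{equation}\label{localconvexity}
\cJ_v(1/2,\chi)\ll C_v(\chi)^{-1/4}\bigl(\|\cW_v\|_1+\|\hat\cW_v\|_1\bigr)\|W_v\|^2.
\end{equation}
We recall from \cite{Ja1,Ja2} that $\cJ_v(s,\chi)$ is a holomorphic multiple of the local $L$-factor, and that it is bounded in vertical strips away from the poles. Moreover, $\gamma(s,\pi_v\times\pi_v\otimes\chi_v)\cJ_v(s,\chi)$ is, up to sign, the integral $\cJ_v(1-s,\chi^{-1})$ formed with the symplectic Fourier transform $\hat\cW_v$.

For finite $v$, divide $\cJ_v$ by the $L$-factor. For infinite $v$, write the $L$-factor as $\prod_{j=1}^4\Gamma_{F_v}(s+\mu_j)$, where $\re\mu_j\geq-7/32$, and multiply $\cJ_v$ by $e^{s^2}\prod_j(s+\mu_j)/(s+\mu_j+1)$. In either case the new function is holomorphic and bounded for $0\leq\re s\leq1$, and it is $\asymp|\cJ_v|$ at $s=1/2$. It satisfies \eqref{lineone}. By the functional equation, it is $\ll C_v(\chi)^{-1/2}\|\hat\cW_v\|_1\|W_v\|^2$ for $\re s=0$. The three lines theorem gives \eqref{localconvexity}.

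Write $\chi_v(\alpha)=|\alpha|_v^{i\tau_v}(\alpha/|\alpha|)^{m_v}$ for $v\mid\infty$. Applying \eqref{localconvexity} to the derivatives of $\cW_v$ along the scalars, we may restrict \eqref{mellin} to $\tau_v\pc1$ and $m_v\pc T_v$ with negligible error. We split this range into $\pc1$ families $\cF$, on each of which $1+|m_v|\asymp M_v$ at the complex places. Put $M:=\prod M_v\pc Q$. The representation $\pi_\mpr$ is an unramified twist of the Steinberg representation for $\mpr\mid\mn$. Hence on $\cF$ we have $Q^2M^4\pc\prod_vC_v(\chi)$, while $\chi$ and $\Ad\pi\otimes\chi$ have conductors $\pc M^2$ and $\pc Q^2M^2$. By the Cauchy--Schwarz inequality, it now suffices to prove
\begin{equation}\label{moments}
\int_\cF|L(1/2,\chi)|^2\,d\chi\pc M,\qquad\int_\cF|L(1/2,\Ad\pi\otimes\chi)|^2\,d\chi\pc QM.
\end{equation}

The characters for which one of these $L$-functions has a pole form a set of measure $\pc1$, and on this set the convexity bound suffices. For the others we use the approximate functional equation \cite[Th.~5.3]{IK}, take out the Euler factors at $S_0$, and separate variables by Mellin inversion. We are left with sums $\sum_{\N\ma\asymp X}c_\ma\chi(\ma)$. In the first case $X\pc M$ and $|c_\ma|\leq X^{-1/2}$. In the second case $X\pc QM$ and $|c_\ma|\leq|\lambda_{\Ad\pi}(\ma)|X^{-1/2}$.

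All $\chi\in\cF$ are close to $1$ on a neighborhood of $1\in\Aa^\times$ of volume $\approx1/M$, on which $\arg\alpha_v\ll1/M_v$. Plancherel's theorem on $\Aa^\times/F^\times$ therefore gives
\[\int_\cF\Bigl|\sum_\ma c_\ma\chi(\ma)\Bigr|^2d\chi\pc M\sum_\mb\sum_\xi|c_\mb c_{\xi\mb}|.\]
Here $\xi\in F^\times$ satisfies $|\xi_v|\asymp1$ for $v\mid\infty$, and $\arg\xi_v\ll1/M_v$ for complex $v$. Multiply $\mb$ by one of finitely many fixed integral ideals to make it principal, and choose a generator $x_1$ of size $\asymp X^{1/n}$ at every archimedean place. Then $x_2:=\xi x_1$ is an integer of the same size.

Each pair $(x_1,x_2)$ contributes $\gg1$ to $L\,\cS(L,r)$ in case (A), for suitable $L\asymp X$ and $r_v\asymp1/M_v$. By \eqref{countA} there are $\pc X+X^2/M$ pairs. This gives the first bound in \eqref{moments}.

For fixed $x_1$, the region for $x_2$ is covered by $O(M)$ translated boxes of size $X/M^2$. It thus contains $O(M+X/M)$ integers. Using $2|c_\ma c_\mb|\leq|c_\ma|^2+|c_\mb|^2$ and \eqref{adjoint}, we bound the second moment in \eqref{moments} by $\pc M^2+QM\pc QM$.
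\end{proof}

\section{The test functions}\label{test}

We now choose $\Phi_v$ and $W_v$ for $v\in S$, and we find the matching functions $\Psi_v$. Fix nonzero smooth functions $\nu_0,\nu_1\geq0$, supported in $[-1,1]$ and $[1,2]$, with $\nu_0(0)>0$. We drop the subscript $v$ when working at one place.

\subsection{Wave packets}
Let $C_0$ be a large absolute constant. A real place is \emph{large} if $T_v\geq Z^{3C_0}$, and \emph{small} otherwise. At each large place we choose a parameter
\[Z^{C_0}\leq R_v\leq(T_v/Z^{C_0})^{1/2},\qquad\text{and we put}\qquad\rho_v:=R_v^2/T_v.\]
At the small places we put $R_v=\rho_v=1$. We use the coordinates
\[\gamma=\begin{pmatrix}t+b&c+a\\c-a&t-b\end{pmatrix},\qquad|\gamma^+|^2=t^2+a^2,\qquad|\gamma^-|^2=b^2+c^2.\]
At a large place, a \emph{wave packet} of frequency $\tau\asymp T$ is a function $P(z)=y^{i\tau}A(z)$ of $z=x+iy\in\Hh^2$, where $A$ is adapted to $(R/T,\rho)$ in the variables $(x,y-1)$. As $Tx^2\pc1$, we may equally use $|z|^{i\tau}$ in place of $y^{i\tau}$.

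\begin{lemma}\label{packets}
Let $P,P'$ be wave packets of frequency $\tau$. For $\det\gamma>0$ we have
\[\int_{\Hh^2}P(\gamma z)\ov{P'(z)}\,dz=\frac{R^3}{T^2}\Bigl(\frac{t+b}{t-b}\Bigr)^{i\tau}A''\Bigl(\frac at,\frac bt,\frac ct\Bigr)+A_0(\gamma).\]
Here $A''$ is adapted to $(1/R,\rho,R/T)$. The function $A_0$ has bounded support modulo scalars, and it is negligible together with all its derivatives.
\end{lemma}

\begin{proof}
First normalize $\det\gamma=1$. The integrand is $|(c-a)z+t-b|^{-2i\tau}A(\gamma z)\ov{A'(z)}$. On its support, both $z$ and $\gamma z$ are at distance $\pc\rho$ from $i$. Hence $\gamma$ is bounded, and $b,c\pc\rho$. The gradient of the phase has length $\asymp T|c-a|$, and the higher derivatives are $\ll T|c-a|$. Each derivative of the amplitude costs $\pc T/R$. Integrating by parts, we may insert a smooth cutoff to the range $c-a\pc1/R$ and put the rest into $A_0$.

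In this range $|t|\asymp1$, and we renormalize to $t=1$. Put $D:=|(c-a)z+1-b|^2\asymp1$ and $e:=(1-b)-(1+b)|z|^2\pc\rho$. Direct calculation gives
\begin{align*}
D\re\gamma z&=2c(1-b)-(c-a)e+(1-b^2+c^2-a^2)x,\\
(1+b)D\Bigl(\frac{1-b}{1+b}\cdot\frac{\im\gamma z}y-1\Bigr)&=(c-a)^2e-2(c-a)(1-b)\bigl(c+(1+b)x\bigr).
\end{align*}
The first identity forces $c\pc R/T$, and hence $a\pc1/R$. Now pass to the variables $Ra$, $b/\rho$, $Tc/R$, $Tx/R$, $(y-1)/\rho$. The two right sides become $R/T$ and $1/T$ times polynomials with bounded coefficients. Therefore the integrand, divided by $((1+b)/(1-b))^{i\tau}$, is adapted to the unit box in these variables. Integration over $z$ supplies the factor $R\rho/T=R^3/T^2$.
\end{proof}

\subsection{The real places}
We take $W_v:=\nu_1$. At a small place we take
\[\Phi_v(\gamma):=\nu_1(\det\gamma)\,\nu_0\bigl((ZT|\gamma^-|)^2\bigr).\]
This is bi-invariant under $\SO_2$, and the spherical function of $\pi_v$ is $1+O(1/Z)$ on its support. So $U_v$ is the projection to the spherical vector, times a scalar $\approx1\approx R/T^2$. We expand $\Phi_v$ into a Fourier series in $t$, multiplied by a cutoff. Up to a negligible function, this writes $\Phi_v$ as a sum of $\pc1$ products $\Phi_1\otimes\Phi_3$ with factors adapted to unit boxes. By \eqref{wedge}, each $\Phi_3$ is matched by a constant multiple of $\nu_1(|\gamma|)f_v(\gamma)$. We write this as $(R^3/T^2)\Psi_v^\circ$, where $\Psi^\circ_v$ is adapted to the unit box.

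At a large place we have $t_v=\pm T$. We take
\[P(z):=y^{iT}\nu_0(Tx/R)\,\nu_1(\rho^{-1}\log y),\qquad\Phi_v(\gamma):=\frac{T^2}{R^3}\,\nu_1(\det\gamma)\int_{\Hh^2}P(\gamma z)P(z)\,dz.\]
Regard $P$ as a right $\SO_2$-invariant function on $\SL_2(\RR)$. Then $U_v$ is a fixed multiple of
\begin{equation}\label{Ureal}
\frac{T^2}{R^3}\iint P(g_1)P(g_2)\,\pi_v(g_1)\,\Pi_v\,\pi_v(g_2^{-1})\,dg_1\,dg_2,
\end{equation}
where $\Pi_v$ denotes the projection to the newvector.

At distance $s\in[1/T,1]$ from $i$, the spherical function is
\[\Xi(z)=\Bigl(\frac2{\pi T\sinh s}\Bigr)^{1/2}\cos\Bigl(Ts-\frac\pi4\Bigr)+O\bigl((Ts)^{-3/2}\bigr).\]
Since $\cosh s=\cosh\log y+x^2/(2y)$, we have $0\leq s-\log y\leq1/(2T)$ on the support of $P$. Thus the part $e^{-iTs}$ of the cosine contributes $\asymp R^2/T^2$ to $\int P\,\Xi$. The part $e^{iTs}$ is smaller by a factor $R^2$, by one integration by parts in $y$. The same holds for the error term. Hence
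\begin{equation}\label{meanvalue}
\Bigl|\int_{\Hh^2}P(z)\Xi(z)\,dz\Bigr|\asymp\frac{R^2}{T^2}.
\end{equation}

The function $\ov{P(-1/z)}$ is a wave packet of frequency $T$. Also, $\gamma\sm0{-1}10$ has coordinates $(a,-t,c,-b)$. So Lemma~\ref{packets} shows that, up to a negligible function, $\Phi_v$ is $((a+c)/(a-c))^{iT}$ times a function adapted to $(1/R,1,R/T,\rho)$ and supported in $|a|\asymp1$. The oscillating factor does not involve $t$. A Fourier series in $t$ therefore writes $\Phi_v$, up to a negligible function, as a sum of $\pc1$ products $\Phi_1\otimes\Phi_3$. Here $\Phi_1$ is adapted to $1/R$, and
\[\Phi_3(\beta)=\Bigl(\frac{a+c}{a-c}\Bigr)^{iT}A(a,b,c),\]
with $A$ adapted to $(1,R/T,\rho)$ and supported in $\pm a\asymp1$ for one choice of sign.

On this support write $\pm\beta=\frac\ell y\sm{-x}{|z|^2}{-1}x$ with $\ell\asymp1$. Then $d\beta$ is a multiple of $\ell^2\,d\ell\,dz$, and $(a+c)/(a-c)=|z|^2$. For each $\ell$, the function $\Phi_3$ is thus a wave packet of frequency $2T$. Conjugation by $\gamma$ acts as $z\mapsto\gamma z$ if $\det\gamma>0$, and it changes the sign of $a$ if $\det\gamma<0$. A multiple of $\nu_1(\det\gamma)f_v(\gamma)$ matches $\Phi_3$. By Lemma~\ref{packets} again, it equals $(R^3/T^2)\Psi_v^\circ$ up to a negligible function, where
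\begin{equation}\label{Psireal}
\Psi^\circ_v(\gamma)=\Bigl(\frac{t+b}{t-b}\Bigr)^{2iT}A^\circ(t,a,b,c).
\end{equation}
Here $A^\circ$ is adapted to $(1,1/R,\rho,R/T)$ and supported in $|t|\asymp1$.

\subsection{The complex places}
Put $G_r(\gamma):=\exp(-\pi|\gamma^+|^2-\pi r^{-2}|\gamma^-|^2)$ and $r_0:=1/(ZT)$. We take
\[\Phi_v:=G_{r_0},\qquad W_v(\alpha):=\nu_1(\re\alpha)\,\nu_0(r_0^{-1}\im\alpha),\]
so that $\|W_v\|^2\approx1/T$. The function $\Phi_v$ is a product $\Phi_1\otimes\Phi_3$ of Gaussians, and it is bi-invariant under $\SU_2$. For $|\det\gamma|\asymp1$ the spherical function is $1+O(T|\gamma^-|)$. Hence $U_v$ is $\Pi_v$ times a scalar $\asymp r_0^4\approx T^{-4}$.

By invariance and homogeneity, it suffices to check \eqref{match} at $\gamma=\diag(e^{s/2},e^{-s/2})$. Conjugation by $\gamma$ fixes the diagonal of $\beta$. It acts by $\sm{\cosh s}{\sinh s}{\sinh s}{\cosh s}$ on two real planes, each spanned by a unit vector of $B_v^+$ and one of $B_v^-$. Put $\mu:=(r+1/r)/2$ and $\mu_0:=(r_0+1/r_0)/2$. The Gaussian integral then gives
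\[f_v(\gamma)=c_1r_0^3(1+\mu_0^2\sinh^2s)^{-1}.\]
Using $|(e^{i\vartheta}\gamma)^\pm|^2=(\cosh s\pm\cos2\vartheta)/2$, we also find
\[\int_{\CC^\times}G_r(\alpha\gamma)|\alpha|_v^2\,d^\times\alpha=c_2r^2\mu\cosh s\,(1+\mu^2\sinh^2s)^{-3/2}.\]
The constants $c_1,c_2>0$ are absolute. The elementary identity
\[\int_1^{\mu_0}\frac{\mu\cosh s}{(1+\mu^2\sinh^2s)^{3/2}}\,\frac{d\mu}{\sqrt{(\mu_0^2-1)(\mu_0^2-\mu^2)}}=\frac1{1+\mu_0^2\sinh^2s}\]
now provides a matching function. It is an integral over $r_0\leq r\leq1$, against a measure of mass $\pc1$, of
\begin{equation}\label{Psicomplex}
T^{-3}(Tr)^{-2}\,\Psi_v^\circ,\qquad\Psi_v^\circ:=r^{-1}G_r.
\end{equation}

\subsection{The finite places}
We take $W_v:=1_{\mo_v^\times}$ for all finite $v\in S$, and $\Phi_\mpr:=1_{\cO_\mpr}$ for $\mpr\neq\mpr_0$. Then $U_\mpr=\vol(\cO_\mpr^\times)\Pi_\mpr$.

Let $\mpr\mid\mn$ lie outside $S_0$, and put $q:=\N\mpr$. Then $\Phi_\mpr=1_{\mo_\mpr}\otimes1_{\cO_\mpr\cap V}$, and the second factor is matched by
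\begin{equation}\label{Psifinite}
\frac1{(q+1)\zeta_\mpr(2)}\bigl(1_{\cO_\mpr}(\gamma)+q^{-1}1_{\cO_\mpr}(\gamma w_\mpr)\bigr).
\end{equation}
To see this, multiply \eqref{match} by $|\det\gamma|_\mpr$. Both sides become invariant under the scalars, under $\cO_\mpr^\times$ on either side, and under $w_\mpr$ on the right. At $\gamma=\diag(\varpi_\mpr^j,1)$ both equal $q^{-1-|j|}$.

The prime $\mpr_0$ serves to meet the hypothesis of Lemma~\ref{siegelweil}. With $n(u):=\sm1u01$, let $\Phi_{\mpr_0}(\gamma)$ be the average of
\[\psi(-u_1-u_2)\,1_{\cO_{\mpr_0}}\bigl(n(-u_1)\gamma n(u_2)\bigr)\]
over $u_1,u_2\in\varpi_{\mpr_0}^{-1}\mo_{\mpr_0}$. Conjugation by $n(u)$ acts on it through the nontrivial character $\psi(2u)$. The average $\mathbf e$ of $\psi(-u)\pi(n(u))$ acts in the Kirillov model as multiplication by $1_{1+\mpr_0}$. The newvector does not vanish at $1$ in this model, and the bound towards Ramanujan controls its norm. Hence
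\begin{equation}\label{p0}
\langle\mathbf e\phi,\phi\rangle\gg1.
\end{equation}

For $v\in S_0$, the function $\Phi_v$ and its $\cO_v^\times$-conjugates lie in a fixed finite set. We write each of them as a finite sum of products $\Phi_1\otimes\Phi_3$ by restricting $t$ to small cosets, and we fix matching functions $\Psi_v^\circ$. At $\mpr_0$ every $\Phi_3$ inherits the character above. By averaging, we arrange that $\Psi_{\mpr_0}^\circ$ has it too.

\subsection{Reduction to a matrix sum}
From now on $R:=\prod_{\text{$v$ real}}R_v$ in global statements. Let $K$ be the product of the groups $\SO_2$ at the large places, with its probability measure. Let $\phi^\sharp$ arise from $\phi$ by applying $\mathbf e$ and the operators $\pi_v(P)$ at the large places. Since $\phi$ is real, Lemma~\ref{shimizu} and \eqref{Ureal} give
\[|I(h')|\approx\frac{T_\RR^2}{NR^3T_\CC^4}\,|\phi^\sharp(h')|^2.\]
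The average of $\phi^\sharp(h\delta k)$ over $\delta\in\cO_{\mpr_0}^\times$ and $k\in K$ is a multiple of $\phi(h)$. By \eqref{meanvalue} and \eqref{p0}, the factor has modulus $\approx R^2/T_\RR^2$. After conjugating $\Phi_{\mpr_0}$ by a suitable $\delta$, we therefore have
\begin{equation}\label{lower}
\frac R{NT_\RR^2T_\CC^4}\,|\phi(h)|^2\pc\int_K|I(hk)|\,dk.
\end{equation}

Now we split $\Phi$ into products $\Phi_1\otimes\Phi_3$ as above. For each product, we write $|I(hk)|=c(k)I(hk)$ with $|c(k)|=1$ and apply the Cauchy--Schwarz inequality on $[\SL_2]$. This gives
\[\Bigl(\int_K|I(hk)|\,dk\Bigr)^2\leq\int_{[\SL_2]}|\phi'\theta_1|^2\cdot\iint_{K\times K}\Bigl|\int_{[\SL_2]}\theta_3(g,hk)\ov{\theta_3(g,hk')}\,dg\Bigr|\,dk\,dk'.\]
The negligible remainders can be discarded. Indeed, for arbitrary data at the real places, \eqref{mellin}--\eqref{localconvexity} and \eqref{tate}--\eqref{wedge} bound the two factors by a fixed power of $Q$ times fixed Schwartz seminorms.

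The first factor is $\pc R^{-1}T_\CC^{-2}$ by Lemma~\ref{unarylemma}. We evaluate the second by Lemma~\ref{siegelweil}. Put $\Psi^\circ:=\prod_v\Psi^\circ_v$, where $\Psi_\mpr^\circ:=1_{\cO_\mpr}$ for $\mpr\notin S_0$. This function depends on the parameters $(ZT_v)^{-1}\leq r_v\leq1$ at the complex places. For $\mm\mid\mn$ of norm $m$, let
\[\cG:=\iint_{K\times K}\bigl|\cE\bigl(\gamma\mapsto m^{-1}\Psi^\circ(k^{-1}h^{-1}\gamma hk'w_\mm)\bigr)\bigr|\,dk\,dk'.\]
The coefficients in \eqref{Psireal}--\eqref{Psifinite} multiply to $\approx R^3N^{-1}T_\RR^{-2}T_\CC^{-3}(T_\CC r_\CC)^{-2}$. Hence \eqref{lower} yields
\begin{equation}\label{reduction}
|\phi(h)|^4\pc1+NT_\RR^2T_\CC^3\sup\frac{\cG}{(T_\CC r_\CC)^2},
\end{equation}
where the supremum is over $\mm$ and the functions $\Psi^\circ$ that occur.

\section{Estimating the matrix sum}\label{matrixsum}

We begin at a single real place.

\begin{lemma}\label{locallemma}
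Let $v$ be real, let $\gamma=t+\beta$, and drop the subscript $v$. If $v$ is large, put $r:=\max(|\beta^-|,R/T)$ and $\sigma:=R/(Tr)$, and let $k,k'$ range over $\SO_2$. If $v$ is small, put $r=\sigma=1$ and $k=k'=1$.

\emph{(a)} The averages over $k,k'$ of $|\Psi^\circ(k^{-1}\gamma k')|$ and of $T^2|\hat\Psi^\circ(Tk^{-1}\gamma k'\bj)|$ are $\pc\sigma/R$. They are negligible unless $|\gamma|\pc1$ and $r\pc\rho$. If $v$ is large, then $\Psi^\circ(0)=0$ and $\hat\Psi^\circ(0)$ is negligible.

\emph{(b)} Let $g(t^*)$ be the average over $k,k'$ of
\[\Bigl|\int_\RR\Psi^\circ\bigl(k^{-1}(t+\beta)k'\bigr)e^{-2\pi itt^*}\,dt\Bigr|.\]
Up to a negligible function, $g$ is majorized by a superposition, of total mass $\pc1$, of functions $H\cdot1_J$. Here $J$ is an interval, $H\leq\sigma^{3/2}/R$, and $H|J|\leq\sigma$.
\end{lemma}

\begin{proof}
For small $v$ this is clear, so let $v$ be large. The coordinates of $k^{-1}\gamma k'$ are given by
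\[t'+ia'=(t+ia)e^{i\vartheta},\qquad b'+ic'=(b+ic)e^{i\vartheta'},\]
where $\vartheta$ and $\vartheta'$ are independent uniform angles.

(a) By \eqref{Psireal}, the function $\Psi^\circ$ is $\pc1$, and it is supported in
\begin{equation}\label{slab}
|t'|\asymp1,\qquad a'\pc1/R,\qquad b'\pc\rho,\qquad c'\pc R/T.
\end{equation}
These conditions confine $\vartheta$ and $\vartheta'$ to sets of measure $\pc1/R$ and $\pc\sigma$. This proves the claims on $\Psi^\circ$.

Integration by parts shows that $\hat\Psi^\circ(t^*,a^*,b^*,c^*)$ is negligible unless $a^*\pc R$, $c^*\pc T/R$ and $|b^*|\asymp T$. In the Fourier integral we substitute $b=ut$, which makes the phase linear in $t$. The integral over $t$ is then negligible unless $t^*-ub^*\pc1$. This forces $t^*\pc T\rho$, and it confines $u$ to an interval of length $\pc1/T$. Hence $\hat\Psi^\circ\pc T^{-1}\cdot R^{-1}\cdot R/T=T^{-2}$. The matrix $\gamma\bj$ has coordinates $(b,-c,t,-a)$. So $T^2\hat\Psi^\circ(T\gamma\bj)$ is also $\pc1$, and it is negligible outside \eqref{slab}.

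(b) Fix $\vartheta'$ in its set of measure $\pc\sigma$. This fixes $b'$. As a function of $t$, the phase in \eqref{Psireal} has derivative
\[-\frac{4Tb'\cos\vartheta}{t'^2-b'^2},\]
and all its derivatives are $\ll T|b'|\pc R^2$. Each derivative of the amplitude costs $\pc R$. We cut the integral smoothly into pieces of length $1/R$. A piece is negligible unless the displayed derivative is within $\pc R$ of $2\pi t^*$ on it.

On \eqref{slab}, both $t'\mp\sqrt{t^2+a^2}$ and $\cos\vartheta\mp t/\sqrt{t^2+a^2}$ are $\pc1/R$. For given $t$, the angle $\vartheta$ lies in a set of measure $\pc1/R$. The average over $\vartheta$ is therefore $\pc R^{-1}$ times the measure of
\begin{equation}\label{sublevel}
\bigl\{t:\ t^2+a^2\asymp1,\ \ 4Tb'G(t)\pm2\pi t^*\pc R\bigr\},\qquad G(t):=\frac t{\sqrt{t^2+a^2}\,(t^2+a^2-b'^2)}.
\end{equation}

If $|b'|<r/2$, then $r\pc R/T$ and $\sigma\approx1$. The set \eqref{sublevel} is then bounded, and it is empty unless $t^*\pc R$. This suffices.

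Now let $|b'|\geq r/2$. For $b'=0$ we would have
\[G'=\frac{a^2-2t^2}{(t^2+a^2)^{5/2}},\qquad G''=\frac{3t(2t^2-3a^2)}{(t^2+a^2)^{7/2}},\]
and these have no common zero. Since $b'\pc\rho$ is small, it follows that $|G'|+|G''|\gg1$. So the range of $t$ splits into $O(1)$ intervals, on each of which $|G'|\gg1$ or $|G''|\gg1$. On such an interval let $t_0$ minimize $|G'|$. Then $|G'(t)|^2\gg|G(t)-G(t_0)|$ there. With $u:=\mp\pi t^*/(2Tb')$, the interval therefore contributes
\[\pc\sigma\bigl(\sigma+|u-G(t_0)|\bigr)^{-1/2}\]
to the measure of \eqref{sublevel}, and it contributes nothing unless $u\pc1$. We decompose dyadically according to $\delta\asymp\sigma+|u-G(t_0)|$, where $\sigma\leq\delta\pc1$. Including the measure of the $\vartheta'$, we obtain $H=\sigma^2R^{-1}\delta^{-1/2}$ and $|J|\ll\delta Tr=\delta R/\sigma$. These satisfy the required bounds up to factors $\pc1$.
\end{proof}

\begin{lemma}\label{gram}
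For any $1\leq X\leq Q$ we have
\[\cG\pc\frac1R+\frac{R^2Y^2r_\CC}{T_\RR^2}+\frac{R^2r_\CC}{T_\RR\sqrt N}\biggl(\frac1{X^2}+\min\Bigl(X^2,\ \frac{X^2}{R^{1/2}}+\frac{XRN^{1/4}}{T_\RR^{1/2}r_\CC}\Bigr)\biggr).\]
\end{lemma}

\begin{proof}
Let $\Sigma(L)$ be the average of
\[L^{-2}\Bigl|\sum_{\gamma\neq0}\Psi^\circ(\alpha k^{-1}h^{-1}\gamma hk'w_\mm)\Bigr|\]
over $k,k'\in K$ and over the idele classes $\alpha$ of module $\sqrt m/L$. Put $L_1:=N^{1/4}T_\RR^{1/2}/r_\CC$. We apply \eqref{tate}, cutting at the point $L=XL_1$. The first integral contributes $O(\int_0^{XL_1}\Sigma(L)\,dL/L)$. By Lemma~\ref{ends}(a), the range $L\leq Q^{-2}$ is negligible.

At the large real places we split the sum dyadically according to the parameter $r_v$ of Lemma~\ref{locallemma}, so that $R_v/T_v\leq r_v\pc\rho_v$. Together with the complex parameters, this defines a tuple $r$. With $\sigma:=\prod\sigma_v\leq1$, we have
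\begin{equation}\label{sigma}
\sigma r_\RR^2\pc R^3/T_\RR^2,\qquad\sigma^{3/2}r_\RR^2\pc R^{5/2}/T_\RR^2.
\end{equation}
Up to a negligible error, only those $\gamma$ count for which $\alpha\iota(\gamma)$ lies in $\alpha_0\cB(r)$. Here $\kappa=w_\mm$, and $\alpha_0$ is an idele of module $\approx1$. By Lemma~\ref{locallemma}(a), each dyadic piece contributes $\pc(\sigma/R)\,\cS_\kappa(|\alpha_0|L,r)$. Hence \eqref{countB} and \eqref{sigma} give
\begin{equation}\label{Sigma1}
\Sigma(L)\pc\frac1R+\frac{R^2}{T_\RR^2}\Bigl(Y^2r_\CC+\frac{L^2r_\CC^3}N\Bigr).
\end{equation}

We claim the further bound
\begin{equation}\label{Sigma2}
\Sigma(L)\pc\frac1R+\frac{R^2}{T_\RR^2}\biggl(Y^2r_\CC+\Bigl(\frac1{R^{1/2}}+\frac{R\sqrt N}{Lr_\CC^2}\Bigr)\frac{L^2r_\CC^3}N\biggr).
\end{equation}
In view of \eqref{Sigma1}, we may assume that there is a large real place and that $Lr_\CC^2\geq R\sqrt N$. Then $\Psi^\circ(0)=0$, so we may sum over all $\gamma=t+\beta$. For fixed $\alpha$ and $\beta$, we apply Poisson summation in $t$. After averaging over $k,k'$, the modulus of the $t$-sum is at most
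\[|\alpha|^{-1}\sum_{t^*\in F}\prod_vg_v(t^*/\alpha_v).\]
At the real places, $g_v$ is as in Lemma~\ref{locallemma}(b). At the complex places, $g_v\ll1$, and it is negligible outside a disc of radius $Z/r_v$. At the finite places, $g_v\leq1_{\mo_v}$, up to bounded factors in size and support at $S_0$. Counting $t^*$ in translated boxes, we obtain
\begin{equation}\label{tsum}
\pc|\alpha|^{-1}\,\frac\sigma R\Bigl(\sigma^{1/2}+\frac{R|\alpha|}{r_\CC^2}\Bigr),\qquad\text{where }|\alpha|\leq\frac{\sqrt N}L.
\end{equation}

The relevant $\beta$ satisfy $\alpha\iota(\beta)\in\alpha_0\cB(r)$, after a bounded change of $\alpha_0$. The $t\in F$ with $\alpha\iota(t)\in\cB(r)$ are the points of a lattice in a symmetric convex body. By comparison with the volume, there are $\gg|\alpha|^{-1}r_\CC$ of them. All the sums $t+\beta$ are distinct, and they lie in a bounded dilate of the box containing the $\beta$. Hence the average over $\alpha$ of $L^{-2}|\alpha|^{-1}\#\{\beta\}$ is
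\[\pc L^{-2}r_\CC^{-1}+\cS_\kappa(L',r)\leq1+\cS_\kappa(L',r)\]
for some $L'\approx L$. Combining this with \eqref{tsum}, \eqref{countB} and \eqref{sigma} proves \eqref{Sigma2}.

Next we treat the second integral in \eqref{tate}. At a complex place, the Fourier transform of $G_r$ is $r^4G_r(r\gamma\bj)$, up to fixed constants. For $\mpr\mid\mn$ outside $S_0$, the Fourier transform of $1_{\cO_\mpr}$ is $(\N\mpr)^{-1}1_{\cO_\mpr}(\gamma w_\mpr)$. The real places are covered by Lemma~\ref{locallemma}(a). Thus $\hat\Psi^\circ$ obeys the majorant that led to \eqref{Sigma1}, with three changes. It is multiplied by $N^{-1}T_\RR^{-2}r_\CC^4=L_1^{-4}$, the element $\kappa$ becomes $\kappa^*$, and $L$ becomes $L^*=L_1^2/L$ as in Lemma~\ref{reflection}. Poisson summation introduces the factor $L^4$, and $L^{-2}\cdot L^4\cdot L_1^{-4}=(L^*)^{-2}$. So the second integral is bounded by the right side of \eqref{Sigma1} at $L=L_1/X$.

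Finally, the polar terms in \eqref{tate} are negligible if there is a large real place. Otherwise $R=1$ and $T_\RR\approx1$, and they are $\pc r_\CC N^{-1/2}(X^{-2}+X^2)$. We substitute $L=XL_1$ into \eqref{Sigma1} and \eqref{Sigma2}, and the lemma follows.
\end{proof}

\section{The endgame}\label{endgame}

For any number in $[1,T_\RR^{1/2}]$, we can choose the $R_v$ so that $R$ agrees with it up to a factor $\approx1$. We may therefore regard $R$ as a free parameter in this interval.

If $Y^2\geq RT_\CC$, then the Fourier bound \eqref{fourier} gives $|\phi(h)|^4\pc NT_\RR^2T_\CC^3/R$. Suppose that $Y^2\leq RT_\CC$. We insert Lemma~\ref{gram} into \eqref{reduction}. Every resulting term decreases with $r_\CC$, so we may take $r_\CC\approx1/T_\CC$. The term involving $Y$ becomes
\[NR^2Y^2T_\CC^2\leq NR^3T_\CC^3\leq NT_\RR^2T_\CC^3/R.\]
In both cases we conclude that
\begin{equation}\label{master}
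\|\phi\|_\infty^4\pc\frac{NT_\RR^2T_\CC^3}R+N^{1/2}T_\RR T_\CC^2R^2\biggl(\frac1{X^2}+\min\Bigl(X^2,\ \frac{X^2}{R^{1/2}}+\frac{XRN^{1/4}T_\CC}{T_\RR^{1/2}}\Bigr)\biggr).
\end{equation}

To prove Theorem~\ref{thm1}, we choose $R:=T_\RR^{4/11}$ and $X:=T_\RR^{1/22}$. Then
\[\frac{T_\RR^2}R=T_\RR^{18/11},\qquad T_\RR R^2=T_\RR^{19/11},\qquad\frac1{X^2}=\frac{X^2}{R^{1/2}}=\frac{XR}{T_\RR^{1/2}}=T_\RR^{-1/11}.\]
The second entry of the minimum gives
\[\|\phi\|_\infty^4\pc NT_\RR^{18/11}T_\CC^3\asymp N|\lambda|_\RR^{9/11}|\lambda|_\CC^{3/4}.\]
As $\eta$ is arbitrarily small, Theorem~\ref{thm1} follows.

To prove Theorem~\ref{thm2}, we choose
\[X:=1,\qquad R:=\min\bigl(T_\RR^{1/2},\ (N^{1/2}T_\RR T_\CC)^{1/3}\bigr),\]
and we use the first entry of the minimum. The first term in \eqref{master} then dominates, so that
\[\|\phi\|_\infty^4\pc NT_\RR^{3/2}T_\CC^3+N^{5/6}T_\RR^{5/3}T_\CC^{8/3}\asymp N|\lambda|_\infty^{3/4}+N^{5/6}|\lambda|_\RR^{5/6}|\lambda|_\CC^{2/3}.\]
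This is Theorem~\ref{thm2}.

\begin{remark}\label{final}
With $R=T_\RR^{1/2}$, the first term in \eqref{master} corresponds exactly to \eqref{goal}. The other term comes from the volume term in \eqref{countB}. It is present because we sum over the traceless matrices $\beta$ in absolute value. To prove \eqref{goal} along these lines when $|\lambda|_\RR$ is much larger than $|\lambda|_\CC(\N\mn)^2$, one would need substantial cancellation in this sum as well.
\end{remark}

\end{document}
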